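\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\N}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathbb X}
\newcommand{\G}{\mathbb G}
\newcommand{\F}{\mathbb F}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Def}{\operatorname{Def}}

\begin{document}
\title[Murphy's law for the supersingular locus]{Murphy's law for intersections of components of the supersingular locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every projective scheme over $\F_{p^2}$ becomes, over $\overline{\F}_p$, the scheme-theoretic intersection of three irreducible components of the supersingular locus of a Siegel modular variety. It follows that, in large genus, no stratification by varieties of Deligne--Lusztig type is compatible with the irreducible components. We obtain a similar universality theorem for unitary Rapoport--Zink spaces of signature $(h-4,4)$.
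\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
This paper concerns the way in which the irreducible components of the basic locus of a Shimura variety meet.

In the Siegel case, Li--Oort \cite{LO} showed that the supersingular locus in genus $g$ has pure dimension $\lfloor g^2/4\rfloor$, and they parametrized its components. For $g=2$ the components are rational curves meeting at superspecial points \cite{KO}. In the unitary case of signature $(h-1,1)$ at an inert prime, Vollaard--Wedhorn \cite{VW} proved that the components of the Rapoport--Zink (RZ) space and all their intersections are closed Deligne--Lusztig varieties. This is the model for a \emph{Bruhat--Tits stratification}. G\"ortz--He--Nie \cite{GHN} classified the cases in which a description of this precise shape holds.

Deligne--Lusztig varieties do not disappear outside their list. By the reduction method (see He \cite{He}), a basic locus can always be cut into pieces dominated by iterated bundles over Deligne--Lusztig varieties. Fox--Imai \cite{FI} and Fox--Howard--Imai \cite{FHI} describe the components in signature $(h-2,2)$ in related terms, and \cite{FI} also computes certain intersections. This leaves open whether intersections of components are always built from Deligne--Lusztig varieties, so that a weak form of the Bruhat--Tits stratification exists in general.

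We show that the answer is no. Already the intersections of three components are arbitrary.

\subsection{}
We now state the results. Let $p$ be any prime and $k=\overline{\F}_p$. Let $\N_g$ be the reduced scheme underlying the RZ space of principally polarized supersingular $p$-divisible groups of dimension $g$. For $l\geq3$ prime to $p$, let $\mathcal S_{g,l}\subset\mathcal A_{g,l}\otimes k$ be the supersingular locus with full level $l$. Irreducible components carry their reduced structure. Intersections are scheme-theoretic unless we say otherwise.

\begin{Theorem}\label{main}
Let $Z$ be a nonempty projective scheme over $\F_{p^2}$. For every sufficiently large $g$ there are irreducible components $Y_1,Y_2,Y_3$ of $\N_g$ such that
\[
Y_1\cap Y_2\cap Y_3\simeq Z\otimes k .
\]
For such $g$, the same holds for $\mathcal S_{g,l}$ when $l$ is sufficiently large.
\end{Theorem}

The scheme $Z$ may be reducible, disconnected or nonreduced. An explicit bound on $g$ is given in \S\ref{triple}. In particular, these intersections satisfy Murphy's law in the sense of Vakil \cite{Va}, over $k$.

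\begin{Corollary}\label{murphy}
The local ring of any $k$-scheme of finite type at a closed point occurs on the intersection of three irreducible components of some $\mathcal S_{g,l}$.
\end{Corollary}

Call a $k$-variety \emph{of Deligne--Lusztig type} if each of its irreducible components receives a dominant rational map from some $X\times\mathbb A^a$, where $X$ is a connected component of a classical Deligne--Lusztig variety. This class contains all iterated Zariski locally trivial bundles with rational fibers over Deligne--Lusztig varieties. It is stable under universal homeomorphisms.

\begin{Corollary}\label{noBT}
Let $g\geq3240$. There is no locally finite partition of $\N_g$ into locally closed subvarieties of Deligne--Lusztig type such that every irreducible component of $\N_g$ is a union of parts.
\end{Corollary}

For unitary groups, one entry of the signature can be kept fixed. Let $p$ be odd. Let $\N_{h-4,4}$ be the reduced supersingular RZ space of signature $(h-4,4)$ for $\mathbb Q_{p^2}/\mathbb Q_p$, at hyperspecial level.

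\begin{Theorem}\label{unitary}
Let $Z$ be a nonempty reduced projective scheme over $\F_{p^2}$. For every sufficiently large $h$, the scheme $Z\otimes k$ is the reduced intersection of finitely many irreducible components of $\N_{h-4,4}$.
\end{Theorem}

We make no claim about the singularities of a single component or about intersections of two components. We have not tried to optimize the bound $3240$.

The proof does not use equations for the components. A flag in the isocrystal divides $\N_g$ into strata. In \S\ref{local} we show that every irreducible component of every such stratum has the full dimension $\lfloor g^2/4\rfloor$. Hence any irreducible subvariety lies in a component of $\N_g$ on which certain inequalities hold. In \S\ref{linear} we define $Z$ by inequalities of this kind, and in \S\ref{triple} we fit all of them into three flags.

Several ingredients come from earlier work. The strata are intersections with semi-infinite orbits. Their use for dimensions and components is due to G\"ortz--Haines--Kottwitz--Reuman \cite{GHKR}, Hamacher--Viehmann \cite{HV} and Xiao--Zhu \cite{XZ}. Proposition \ref{dimension} is a form of their results, which we prove directly. Our proof attaches a linear-algebraic local model to a stratum, as He--Luo--Shi and Zachos--Zhao do for Bruhat--Tits strata (see \cite{ZZ}). The families in \S\ref{grass} generalize those of Moret-Bailly \cite{MB}. Lemma \ref{reineke} is essentially Reineke's realization of projective varieties as quiver Grassmannians \cite{Re}.

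\section{Rapoport--Zink spaces}

\subsection{Preliminaries}\label{prelim}
We use covariant Dieudonn\'e theory. Let $\E$ be the $p$-divisible group of a supersingular elliptic curve over $k$, and let $\Lambda_1$ be its Dieudonn\'e module. The ring $O_D=\operatorname{End}(\E)$ acts on $\Lie\E$ through its residue field $\F_{p^2}$. The \emph{rank} of a supersingular isocrystal is half of its dimension.

Let $\LL_n$ be the reduced scheme underlying the RZ space of pairs $(X,\rho)$, where $\rho:\E^n\to X$ is a quasi-isogeny. Its $k$-points are the Dieudonn\'e lattices in $\Lambda_1^n[1/p]$.

To define $\N_g$, fix a principally polarized supersingular $p$-divisible group $\X$ of dimension $g$. One considers principally polarized $X$ with a quasi-isogeny $\rho:\X\to X$ respecting the polarizations. The $k$-points of $\N_g$ are the self-dual Dieudonn\'e lattices in the isocrystal of $\X$. Up to isomorphism, $\N_g$ does not depend on $\X$.

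We will use the following standard facts.
\begin{enumerate}
\item[(a)] (Rigidity.) A homomorphism of $p$-divisible groups over a complete noetherian local $k$-algebra is determined by its closed fiber.
\item[(b)] The locus where a quasi-homomorphism is a homomorphism is a closed subscheme; see the proof of \cite[Proposition 2.9]{RZ}. Over a reduced scheme locally of finite type over $k$, the property can thus be checked on $k$-points.
\item[(c)] The scheme $\LL_1$ is discrete, with points $V^j\Lambda_1$ for $j\in\mathbb Z$.
\item[(d)] The scheme $\N_g$ is locally of finite type. Its irreducible components are projective of dimension $\lfloor g^2/4\rfloor$; see \cite[Theorem 3.25, Proposition 2.32]{RZ} and \cite[Theorem 4.9]{LO}.
\item[(e)] (Uniformization, \cite[Theorem 6.30]{RZ}.) There is an \'etale morphism $\N_g\to\mathcal S_{g,l}$ whose nonempty fibers are the orbits of $\Gamma(l)$. Here $\Gamma(l)$ is the principal congruence subgroup of level $l$ in a $p$-arithmetic group $\Gamma$ acting properly discontinuously on $\N_g$. In particular, for $x\in\N_g(k)$, the scheme $\Spec\widehat{\mathcal O}_{\N_g,x}$ is the reduced supersingular locus in the universal polarized deformation space of $X_x$.
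\end{enumerate}

\subsection{Volume functions}
For lattices $M,M'$ in the same isocrystal, put
\[
[M:M']=\operatorname{length}\bigl(M/(M\cap M')\bigr)-\operatorname{length}\bigl(M'/(M\cap M')\bigr).
\]
Consider $\LL_n$ or $\N_g$. Write $\X$ for the framing object, $\mathbb M$ for its Dieudonn\'e module, and $N=\mathbb M[1/p]$. For a subisocrystal $P\subset N$, let $\X_P\subset\X$ be the $p$-divisible subgroup with Dieudonn\'e module $\mathbb M\cap P$. Define
\[
v_P(M)=[M\cap P:\mathbb M\cap P].
\]

\begin{Lemma}\label{subgroups}
The function $v_P$ extends to an upper semicontinuous function on the whole scheme. Let $T$ be a reduced locally closed subscheme on which it is constant. Then there is a $p$-divisible subgroup $X_P\subset X_T$ such that $\rho$ induces a quasi-isogeny $\X_{P,T}\to X_P$.
\end{Lemma}

\begin{proof}
Locally, choose $a$ such that $p^a\rho$ is an isogeny. The group scheme $K=\ker(p^a\rho)\cap\X_P$ is finite. Its fiber at a lattice $M$ has order $p^{a\dim P+v_P(M)}$. This gives the first claim.

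Over $T$, the scheme $K$ has constant rank and is therefore flat. The quotient $\X_{P,T}/K$ is a $p$-divisible group, and it embeds in $X_T$. Its image does not depend on $a$, so these local constructions glue.
\end{proof}

\section{Local models for flag strata}\label{local}

Let $N$ be the polarized isocrystal defining $\N_g$. A \emph{flag} is a chain $\PP$ of subisocrystals of $N$ which is stable under $P\mapsto P^\perp$. Subisocrystals correspond to subspaces of a quaternion hermitian space over $\mathbb Q_p$ of dimension $g$. Such a space has Witt index $\lfloor g/2\rfloor$. Hence every flag can be refined to a \emph{complete} flag
\[
0=P_0\subset P_1\subset\dots\subset P_g=N,\qquad \operatorname{rank}P_i=i,\quad P_i^\perp=P_{g-i}.
\]
A \emph{stratum} of a complete flag is a reduced locally closed subscheme of $\N_g$ obtained by fixing the values of all $v_{P_i}$. Put $e=\lfloor g^2/4\rfloor$ and $i'=g+1-i$.

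\subsection{The local model}
Let $R$ be a local ring. Let $H$ be a free $R$-module of rank $2g$ with a perfect alternating form, and let $H_\bullet$ be a chain of direct summands with $\operatorname{rank}H_i=2i$ and $H_i^\perp=H_{g-i}$. Suppose we are given rank one summands $\ell_i\subset H_i/H_{i-1}$ such that $\ell_i$ is orthogonal to $\ell_{i'}$.

Let $\mathrm M$ be the functor on $R$-algebras of Lagrangian direct summands $\mathcal F\subset H$ such that the image of $\mathcal F\cap H_i$ in $H_i/H_{i-1}$ is $\ell_i$ for every $i$.

\begin{Lemma}\label{model}
We have $\mathrm M\simeq\mathbb A^e_R$.
\end{Lemma}

\begin{proof}
Split off hyperbolic summands successively. This gives a basis $e_i,f_i\in H_i$ $(1\leq i\leq g)$ in which $f_i$ lifts a generator of $\ell_i$ and
\[
\langle e_i,e_j\rangle=\langle f_i,f_j\rangle=0,\qquad \langle e_i,f_j\rangle=\delta_{i,j'}.
\]
A rank $g$ summand with the prescribed images has a unique basis of the form
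\[
\tilde f_j=f_j+\sum_{i<j}t_{ij}e_i,
\]
and every choice of the $t_{ij}$ occurs. Set $t_{ij}=0$ for $i\geq j$. Then $\langle\tilde f_j,\tilde f_{i'}\rangle=t_{ij}-t_{j'i'}$. So the summand is Lagrangian if and only if $t_{ij}=t_{j'i'}$ for all $i<j$.

The involution $(i,j)\mapsto(j',i')$ of the set of pairs $i<j$ has $\lfloor g/2\rfloor$ fixed points. It therefore has $\frac12\bigl(\binom g2+\lfloor g/2\rfloor\bigr)=e$ orbits.
\end{proof}

\subsection{Components adapted to a flag}

\begin{Proposition}\label{dimension}
Every irreducible component of a stratum $S$ has dimension $e$.
\end{Proposition}

\begin{proof}
By \S\ref{prelim}(d), it suffices to show that $\dim_xS\geq e$ for every $x\in S(k)$. The group $X_x$ has a filtration by the subgroups $X_{x,i}$ attached to the $P_i$. Its graded pieces are isomorphic to $\E$.

Let $\mathcal D$ be the functor, on artinian local $k$-algebras, of deformations of the filtered polarized group $X_x$ which induce the trivial deformation of each graded piece. It is a closed subfunctor of $\Def(X_x,\lambda_x)\times\prod_i\Def(X_{x,i})$, so it is pro-representable.

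Let $R'\to R$ be a small surjection, with trivial divided powers on its kernel, and let $(X,\lambda,X_\bullet)\in\mathcal D(R)$. By rigidity the composite $X_i\to X\simeq X^\vee\to X_{g-i}^\vee$ is zero. Evaluating the Dieudonn\'e crystals of the $X_i$ on $R'$ therefore gives a chain $H_\bullet$ as above. The constant lifts of the graded pieces give lines $\ell_i$. The duality between the pieces of indices $i$ and $i'$ is constant, again by rigidity, so $\ell_i\perp\ell_{i'}$.

By Grothendieck--Messing theory \cite[V.1.6]{Me}, lifts to $\mathcal D(R')$ correspond to lifts of the Hodge filtration from $\mathrm M(R)$ to $\mathrm M(R')$. Lemma \ref{model} shows that $\mathcal D$ is formally smooth of dimension $e$. It also shows that $\mathcal D\to\Def(X_x,\lambda_x)$ is injective on tangent spaces, hence a closed immersion.

Write $\mathcal D=\operatorname{Spf}A$ with $A\simeq k[[t_1,\dots,t_e]]$. The universal filtered group $X$ algebraizes over $\Spec A$. It is supersingular at every point, because its graded pieces are. By \S\ref{prelim}(e), the reduced ring $A$ is a quotient of $\widehat{\mathcal O}_{\N_g,x}$. In particular $\rho$ is defined over $\Spec A$.

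By rigidity, the composites $\X_{P_i}\to X/X_i$ and $X_i\to\X/\X_{P_i}$ vanish. Thus $\rho$ restricts to quasi-isogenies $\X_{P_i}\to X_i$, and their heights are constant. Hence $\Spec A\to\N_g$ factors through $S$, and $\dim_xS\geq e$.
\end{proof}

\begin{Corollary}\label{adapted}
Let $Z'\subset\N_g$ be an irreducible closed subvariety and let $\PP$ be a flag. There is an irreducible component $Y\supset Z'$ of $\N_g$ such that
\[
\min_Yv_P=\min_{Z'}v_P\qquad\text{for all }P\in\PP .
\]
\end{Corollary}

\begin{proof}
Refine $\PP$ to a complete flag. The generic point of $Z'$ lies in an irreducible component $S_0$ of a stratum. By Proposition \ref{dimension}, the closure $Y$ of $S_0$ is an irreducible component of $\N_g$. By semicontinuity, both minima equal the value of $v_P$ on $S_0$.
\end{proof}

We say that such a $Y$ is \emph{adapted} to $(Z',\PP)$.

\section{Projective schemes in the linear Rapoport--Zink space}\label{linear}

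\subsection{Grassmannians}\label{grass}
Fix $0<u<n$. Put $\Lambda=\Lambda_1^n$ and identify $\Lie\E^n=\Lambda/V\Lambda$ with $k^n$. Let $\LL_n^u\subset\LL_n$ be the open and closed subscheme where $[M:\Lambda]=u$.

Over any $k$-scheme, the functor $\Lie$ gives a bijection between finite locally free subgroups of $\E^n[F]=\alpha_p^n$ of order $p^u$ and subbundles of $\mathcal O^n$ of rank $u$ \cite[VII$_A$, 7.4]{SGA}. Taking quotients gives a morphism
\[
\Gr:=\Gr(u,n)\longrightarrow\LL_n^u .
\]
The subgroup is recovered as $\ker\rho$. So this morphism is a proper monomorphism, hence a closed immersion. The lattice $M_U$ attached to $U\subset k^n$ satisfies
\[
\Lambda\subset M_U\subset V^{-1}\Lambda,\qquad VM_U/V\Lambda=U .
\]

For a subisocrystal $Q$, let $\bar Q\subset k^n$ be the image of $\Lambda\cap Q$. The map $\mathrm{GL}_n(O_D)\to\mathrm{GL}_n(\F_{p^2})$ is surjective, so every $\F_{p^2}$-rational subspace is of this form. Applying $V$, we find
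\begin{equation}\label{schubert}
v_Q(M_U)=\dim(U\cap\bar Q).
\end{equation}
For an integer $c$, define reduced closed subschemes
\[
C(Q,c)=\{v_Q\geq c\}\subset\LL_n^u,\qquad
D(Q,c)=\{U\mid\dim(U\cap\bar Q)\geq c\}\subset\Gr .
\]
By \eqref{schubert}, $D(Q,c)\subset C(Q,c)$. For $Q\neq0$, the variety $D(Q,1)$ is the image of the smooth irreducible variety of pairs $(\ell,U)$ with $\ell$ a line in $U\cap\bar Q$. In particular it is irreducible.

We call the following $2n$ pairs $(Q,c)$ the \emph{coordinate pairs}:
\begin{itemize}
\item the isocrystal of one factor of $\E^n$, with $c=0$;
\item the isocrystal of all factors but one, with $c=u-1$.
\end{itemize}
For each of them $D(Q,c)=\Gr$.

\begin{Lemma}\label{cutGr}
The intersection of the $C(Q,c)$ over the coordinate pairs is $\Gr$.
\end{Lemma}

\begin{proof}
The intersection contains $\Gr$. We prove the converse.

Let $Q$ be the $j$-th factor. If $v_Q(M)\geq0$, then $M\cap Q\supset\Lambda\cap Q$ by \S\ref{prelim}(c). By \S\ref{prelim}(b), the restriction of $\rho$ to the $j$-th factor is a homomorphism over $C(Q,0)$.

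Let $Q$ omit the $j$-th factor. If $v_Q(M)\geq u-1$, then
\[
[\mathrm{pr}_j(M):\Lambda_1]=u-v_Q(M)\leq1,
\]
so $\mathrm{pr}_j(M)\subset V^{-1}\Lambda_1$. Hence the composite of $\mathrm{pr}_j\circ\rho^{-1}$ with $\E\to\E/\E[F]$ is a homomorphism over $C(Q,u-1)$.

Over the intersection, $\rho$ is therefore an isogeny of degree $p^u$ whose kernel lies in $\E^n[F]$.
\end{proof}

\subsection{Equations for a projective scheme}\label{equations}
Let $Z\subset\mathbb P^m$ be nonempty and defined over $\F_{p^2}$. From now on we also write $Z$ for $Z\otimes k$. Let $S_d$ be the space of forms of degree $d$ in $x_0,\dots,x_m$. Choose $d\geq2$ and a rational subspace $I\subset S_d$ which defines $Z$ as a scheme. We may assume $m\geq1$. Put
\[
A=(S_d/I)^*,\qquad B=S_{d-1}^*,
\]
and let $\partial_j:A\to B$ be the transpose of multiplication by $x_j$.

\begin{Lemma}\label{reineke}
The scheme $Z$ represents the functor sending a $k$-scheme $T$ to the set of pairs of line subbundles $\ell\subset A_T$, $\ell'\subset B_T$ with $\partial_j\ell\subset\ell'$ for all $j$.
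\end{Lemma}

\begin{proof}
Evaluation at a point of $Z$ gives such a pair. Conversely, let $\alpha,\beta$ be local generators of $\ell,\ell'$. There are functions $z_j$ with $\alpha(x_jf)=z_j\beta(f)$ for all $f\in S_{d-1}$. Since $\alpha$ is nowhere zero, locally some $z_j$ is a unit. After renumbering and rescaling $\beta$, assume $z_0=1$.

Then $\beta(f)=\alpha(x_0f)$ and $\alpha(x_jf)=z_j\alpha(x_0f)$. Replacing the variables by $x_0$ one at a time, we see that $\alpha$ and $\beta$ are both $\alpha(x_0^d)$ times evaluation at $z$. So $\alpha(x_0^d)$ is a unit. The point $z$ lies in $Z$ because $\alpha$ kills $I$, and it is uniquely determined by the pair.
\end{proof}

Identify $A\oplus B^{m+1}$ with $k^n$, compatibly with the $\F_{p^2}$-structures, and put $u=m+2$. We embed $Z$ in $\Gr=\Gr(u,n)$ by
\[
(\ell,\ell')\longmapsto\ell\oplus\ell'^{\,\oplus(m+1)}.
\]
Consider the following $m+4$ rational subspaces of $k^n$:
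\begin{itemize}
\item the summand $A$ and the $m+1$ summands $B$;
\item the diagonal of $B^{m+1}$;
\item the graph of $(\partial_0,\dots,\partial_m):A\to B^{m+1}$.
\end{itemize}
Write them as $\bar Q_1,\dots,\bar Q_{m+4}$ and set $c_i=1$ for these indices. Append the coordinate pairs. We get pairs $(Q_i,c_i)$ for $1\leq i\leq r$, where
\[
r=2n+m+4 .
\]
Put $C_i=C(Q_i,c_i)$ and $D_i=D(Q_i,c_i)$. Each $D_i$ is irreducible.

\begin{Proposition}\label{cutZ}
As closed subschemes of $\LL_n^u$, we have $Z\subset D_i$ for all $i$, and $\bigcap_iC_i=Z$.
\end{Proposition}

\begin{proof}
Let $i\leq m+4$. Over $Z$, the universal subbundle contains a line subbundle of $\bar Q_i\otimes\mathcal O_Z$. So $Z\to\Gr$ lifts to the smooth variety of pairs considered in \S\ref{grass}, and it factors through the reduced image $D_i$. For the other indices $D_i=\Gr$. This proves the first claim and the inclusion $Z\subset T:=\bigcap_iC_i$.

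By Lemma \ref{cutGr}, $T\subset\Gr$. A $k$-point $U$ of $T$ has dimension $m+2$ and meets each of the $m+2$ summands of $k^n$. It is therefore the sum of one line from each summand. For $i\leq m+4$, the space $\bar Q_i$ projects injectively to one of the summands. Hence $\dim(U\cap\bar Q_i)=1$.

Thus $T$ lies in the open subscheme $\{v_{Q_i}=1\}$ of the reduced scheme $C_i$. Lemma \ref{subgroups} provides a subgroup $X_{Q_i}$ there, which we restrict to $T$. Over $T$, the isogeny $\rho$ induces an isogeny $(\E^n)_{Q_i}\to X_{Q_i}$ of degree $p$. The Lie algebra of its kernel is a line subbundle of $\bar Q_i\otimes\mathcal O_T$ contained in the universal subbundle $\mathcal U$.

The line subbundles in the $m+2$ summands give $\mathcal U=\ell\oplus\ell'_0\oplus\dots\oplus\ell'_m$. The one in the diagonal shows that all $\ell'_j$ equal a single $\ell'$. The one in the graph shows that $\partial_j\ell\subset\ell'$. By Lemma \ref{reineke}, $T\subset Z$.
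\end{proof}

\section{Intersections of three components}\label{triple}

Keep the notation of \S\ref{equations}, and let $g\geq2rn$. We prove Theorem \ref{main} for $\N_g$.

\subsection{The three flags}\label{flags}
Let $\G_i=\E^n$ for $1\leq i\leq r$ and $\G_i=\E$ for $r<i\leq b$. Choose $b\geq r$ and $\epsilon\in\{0,1\}$ so that
\begin{equation}\label{blocks}
\X=\G_1\times\dots\times\G_b\times\E^{\epsilon}\times\G_b^\vee\times\dots\times\G_1^\vee
\end{equation}
has dimension $g$. Give each $\G_i\times\G_i^\vee$ its hyperbolic principal polarization, and give $\E^\epsilon$ a principal polarization. We use $\X$ as the framing object and call the factors in \eqref{blocks} \emph{blocks}.

Replacing $\G_i,\G_i^\vee$ by $X_i,X_i^\vee$ for $i\leq r$ defines a monomorphism
\[
\iota:(\LL_n^u)^r\longrightarrow\N_g .
\]
Its restriction to $\Gr^r$ is a closed immersion. Let $\delta:\LL_n^u\to(\LL_n^u)^r$ be the diagonal.

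Let $\PP^+$ be the flag formed by the partial sums of the blocks starting from the left. Let $\PP^-$ be formed in the same way starting from the right. Write $N_{<i}$ for the isocrystal of the first $i-1$ blocks. Let $\Delta$ be the isocrystal of the diagonal $\E^n\subset\G_1\times\dots\times\G_r$; it is isotropic. We define three irreducible subvarieties and three flags:
\[
\begin{array}{ll}
Z_1=\iota(D_1\times\dots\times D_r),\quad&
\PP_1=\PP^+\cup\{N_{<i}\oplus Q_i,\ (N_{<i}\oplus Q_i)^\perp\}_{i\leq r},\\[2pt]
Z_2=\iota(\Gr^r),&\PP_2=\PP^-,\\[2pt]
Z_3=\iota\delta(\Gr),&\PP_3=\{\Delta,\Delta^\perp\}.
\end{array}
\]
Here $Q_i$ is placed in the $i$-th block. By Corollary \ref{adapted}, we can choose a component $Y_j$ adapted to $(Z_j,\PP_j)$ for $j=1,2,3$.

\subsection{The intersection}

\begin{Theorem}\label{intersection}
We have $Y_1\cap Y_2\cap Y_3=\iota\delta(Z)$ as schemes.
\end{Theorem}

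\begin{proof}
By Proposition \ref{cutZ}, $\iota\delta(Z)$ is a closed subscheme of each $Z_j$. Hence it is contained in $T=Y_1\cap Y_2\cap Y_3$. We prove the reverse inclusion in three steps.

\emph{Step 1: the universal group splits over $T$.}
Let $P^+\in\PP^+$, and let $P^-\in\PP^-$ be the sum of the remaining blocks. A self-dual lattice $M$ satisfies $[M:\mathbb M]=0$ and contains $(M\cap P^+)\oplus(M\cap P^-)$. Therefore
\begin{equation}\label{split}
v_{P^+}(M)+v_{P^-}(M)\leq0,
\end{equation}
with equality if and only if $M$ is this direct sum.

On $\iota(\Gr^r)$ the two functions are constant, with values $a$ and $-a$, say. By adaptedness, $v_{P^+}\geq a$ on $Y_1$ and $v_{P^-}\geq-a$ on $Y_2$. By \eqref{split}, both are equalities at every point of $T$.

Let $Y_1^\circ\subset Y_1$ be the open subscheme on which all $v_P$ with $P\in\PP^+$ take their minimal values. Define $Y_2^\circ\subset Y_2$ in the same way using $\PP^-$. We have shown that $T\subset Y_1^\circ\cap Y_2^\circ$.

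Both open subschemes are reduced. Lemma \ref{subgroups} gives subgroups $X_{P^+}$ over $Y_1^\circ$ and $X_{P^-}$ over $Y_2^\circ$. Over $T$, the map $X_{P^+}\times X_{P^-}\to X$ is an isomorphism on fibers, hence an isomorphism. Since this holds for every $P^+$, the group $X_T$ is a product of blocks, compatibly with $\rho$ and \eqref{blocks}. The principal polarization identifies each of the last $b$ blocks with the dual of the opposite block.

\emph{Step 2: the $i$-th block is a point of $C_i$.}
The blocks of $X_T$ are the restrictions to $T$ of the graded pieces of the filtration $(X_P)_{P\in\PP^+}$ over $Y_1^\circ$. Since $Y_1^\circ$ is reduced, these graded pieces define morphisms to the reduced RZ spaces of the blocks. Their heights are the same as on $Z_1$.

By \S\ref{prelim}(c), the pieces belonging to $\G_i$ for $i>r$ and to $\E^\epsilon$ are constant and equal to these groups. For $i\leq r$, we obtain a morphism $Y_1^\circ\to\LL_n^u$, $M\mapsto\operatorname{gr}_iM$. We have
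\[
v_{N_{<i}\oplus Q_i}(M)=(i-1)u+v_{Q_i}(\operatorname{gr}_iM).
\]
The left side is at least $(i-1)u+c_i$ on $Z_1$, hence on $Y_1$. As $Y_1^\circ$ is reduced, the morphism factors through $C_i$. Restricting to $T$, we find that the inclusion $T\to\N_g$ equals $\iota(X_1,\dots,X_r)$ with $X_i\in C_i(T)$.

\emph{Step 3: the blocks coincide.}
At a $k$-point of $T$, let $M_i$ be the lattice of $X_i$. Then $M\cap\Delta$ is identified with $\bigcap_iM_i$, so $v_\Delta(M)\leq u$. On the other hand $v_\Delta=u$ on $Z_3$, so $v_\Delta\geq u$ on $Y_3$. Thus $T$ lies in the open subscheme $\{v_\Delta=u\}$ of $Y_3$.

Lemma \ref{subgroups} gives a subgroup $X_\Delta$ on this open subscheme. Over $T$, each projection $X_\Delta\to X_i$ is a homomorphism and also a quasi-isogeny of height zero. It is therefore an isomorphism,ompatible with the quasi-isogenies from $\E^n$.

Hence $X_1=\dots=X_r$ in $\LL_n^u(T)$. By Step 2 and Proposition \ref{cutZ}, this common point lies in $Z(T)$. So $T\subset\iota\delta(Z)$.
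\end{proof}

\section{Global consequences}

\begin{proof}[Proof of Theorem \ref{main}]
The statement for $\N_g$ is Theorem \ref{intersection}. Let $Y=Y_1\cup Y_2\cup Y_3$, a projective scheme. By \S\ref{prelim}(e), only finitely many $\gamma\in\Gamma$ satisfy $\gamma Y\cap Y\neq\emptyset$. An element $\gamma\neq1$ belongs to $\Gamma(l)$ for only finitely many $l$.

For large $l$, the morphism $Y\to\mathcal S_{g,l}$ is therefore injective on $k$-points. It is also proper and unramified, so it is a closed immersion. The images of the $Y_j$ are irreducible components of $\mathcal S_{g,l}$, and their intersection is isomorphic to $Z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{murphy}]
Take a projective closure $Z'$ of an affine neighborhood of the given point. It descends to a finite extension of $\F_{p^2}$. Regard the descended scheme as a projective $\F_{p^2}$-scheme $Z$. Then $Z'$ is open and closed in $Z\otimes k$, and Theorem \ref{main} applies.
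\end{proof}

\begin{proof}[Proof of Corollary \ref{noBT}]
Let $Z$ be an ordinary elliptic curve over $\F_p$, embedded as a plane cubic. In \S\ref{equations} we can take $m=2$ and $d=3$. Then
\[
n=9+3\cdot6=27,\qquad r=60,\qquad 2rn=3240 .
\]
By Theorem \ref{intersection}, $Z$ is an intersection of components of $\N_g$.

Suppose that a partition as in the statement exists. Then $Z$ is a finite union of parts, so it receives a dominant rational map from some $X\times\mathbb A^a$. The source is smooth, so this map is a morphism. It factors through a nonconstant morphism $X\to Z$, defined over a finite field. This gives an injection $H^1(Z,\overline{\mathbb Q}_\ell)\to H^1(X,\overline{\mathbb Q}_\ell)$ commuting with a power of Frobenius.

The Frobenius eigenvalues on the compactly supported cohomology of a Deligne--Lusztig variety are roots of unity times rational powers of $p$; see \cite{Lu} and \cite[III.2.3]{DM}. By Poincar\'e duality the same is true for $H^1(X)$. This contradicts the ordinarity of $Z$.
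\end{proof}

\section{The unitary case}

Let $p$ be odd, and fix an action of $O=\mathbb Z_{p^2}$ on $\E$ of signature $(1,0)$. In this section all groups, lattices and subisocrystals are $O$-stable, and duals carry the conjugate of the dual action. The scheme $\N_{h-4,4}$ has dimension $2(h-4)$ by the dimension formula of \cite{Ha}. The description of completed local rings in \S\ref{prelim}(e) remains valid \cite[Theorem 6.30]{RZ}.

The constructions of \S\ref{grass} are unchanged. Indeed, $O$ acts on $\Lie\E^n$ by scalars, and $\mathrm{GL}_n(O)$ surjects onto $\mathrm{GL}_n(\F_{p^2})$. We take $u=2$. The space $M_U/VM_U$ is an extension of $M_U/\Lambda$ by $k^n/U$, and $O$ acts on these two spaces through conjugate characters. So the group $X_U$ and its dual both have signature $(n-2,2)$.

For $h\geq2n$, form \eqref{blocks} in dimension $h$ with $r=1$. This gives a closed immersion
\[
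\iota:\Gr(2,n)\longrightarrow\N_{h-4,4}.
\]
Only the polarized isocrystal of $\X$ matters for the framing. It has Witt index $\lfloor h/2\rfloor$, so every flag can be completed.

\begin{Lemma}\label{unitaryadapted}
Corollary \ref{adapted} holds for $\N_{h-4,4}$.
\end{Lemma}

\begin{proof}
In the proof of Proposition \ref{dimension}, only the local model changes. The graded pieces have signature $(1,0)$ or $(0,1)$, so they have no nontrivial deformations. The module $H$ is the sum of two dual eigenspaces of rank $h$. An $O$-stable Lagrangian is determined by its part in one eigenspace, and we choose the eigenspace in which this part has rank $4$. Compatibility with $H_\bullet$ says that this part lies in a prescribed Schubert cell of $\Gr(4,h)$.

Record the signatures of the graded pieces by a word with four letters $1$ and $h-4$ letters $0$. The dimension of the cell is the number of pairs of positions at which a $0$ precedes a $1$. The pieces of indices $i$ and $h+1-i$ are dual, so they have the same signature. Thus the word is a palindrome, and exactly half of the $4(h-4)$ pairs of unequal letters are counted. The local model is $\mathbb A^{2(h-4)}$, as required.
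\end{proof}

\begin{Lemma}\label{ranktwo}
Let $Z$ be a reduced projective scheme over $\F_{p^2}$. For some $n$, the scheme $Z\otimes k$ is the reduced intersection of finitely many varieties $D(Q,1)\subset\Gr(2,n)$.
\end{Lemma}

\begin{proof}
After a Veronese embedding, $Z\subset\mathbb P^m$ with $m\geq1$ is defined by linear forms and binomials $x_ax_b-x_cx_d$. Let $n=2m+2$, with coordinates $(x,y)$ on $k^n$. For independent rational linear forms $\xi,\eta$, the equation $(\xi\wedge\eta)|_U=0$ defines $D(Q,1)$ with $\bar Q=\ker\xi\cap\ker\eta$.

The equations $x_a\wedge x_b=0$ and $y_a\wedge y_b=0$ say that both projections of $U$ have rank at most one. That is, $U=\langle(x,0),(0,y)\rangle$ for some $x,y\in\mathbb P^m$. For linear forms $\xi_1,\dots,\xi_4$, the two-form
\[
(\xi_1(x)+\xi_4(y))\wedge(\xi_3(x)+\xi_2(y))
\]
takes the value $\xi_1(x)\xi_2(y)-\xi_3(x)\xi_4(y)$ on this basis of $U$.

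We can therefore impose the equations $x_ay_b=x_by_a$, which define the diagonal. We can also impose $x_ay_b=x_cy_d$ for each binomial of $Z$, and $\xi(x)y_a=0$ for each linear equation $\xi$ of $Z$ and all $a$. Together these cut out $Z$ as a set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unitary}]
Let $(Q_i,c_i)$ run over the pairs from Lemma \ref{ranktwo} and the coordinate pairs, and let $h\geq2n$. By Lemma \ref{unitaryadapted}, we can choose:
\begin{itemize}
\item a component $Y_0$ adapted to $\iota(\Gr(2,n))$ and $\PP^-$;
\item for each $i$, a component $Y_i$ adapted to $\iota(D(Q_i,c_i))$ and $\PP^+\cup\{Q_i,Q_i^\perp\}$.
\end{itemize}
All of them contain $\iota(Z)$.

Let $M$ be a $k$-point of their intersection. By \eqref{split}, $M$ is the direct sum of its blocks, and these have the same volumes as on $\iota(\Gr(2,n))$. By \S\ref{prelim}(c) and self-duality, $M$ is determined by its first block $M_1$. This block satisfies $[M_1:\Lambda]=2$ and $v_{Q_i}(M_1)\geq c_i$ for all $i$. Lemma \ref{cutGr}, formula \eqref{schubert} and Lemma \ref{ranktwo} give $M_1\in Z(k)$. Hence the reduced intersection is $\iota(Z)$.
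\end{proof}

\end{document}
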